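\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{problem}{Problem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\fin}{end}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{\bf A spectral Dirac theorem and its bipartite analogues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{130mm}
\small\noindent{\bf Abstract:} Dirac's theorem of 1952 states that a graph
of order $n\geq3$ and minimum degree at least $n/2$ is Hamiltonian. We prove
that $n$ can be replaced by the Laplacian spectral radius, provided that the
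algebraic connectivity is at least $(\log n)^C$. The degree bound is best
possible. In particular, every $d$-regular graph with second eigenvalue at
most $d-(\log n)^C$ is Hamiltonian, and for graphs of at least
polylogarithmic degree the Laplacian eigenratio that forces a Hamilton cycle
is exactly $1/2$. We also obtain sharp conditions for path covers, for
Hamilton cycles in balanced bipartite graphs, and for Hamilton paths in
nearly balanced bipartite graphs. The proofs rest on a structural theorem
that turns a well-connected fractional perfect matching with small weights
into a Hamilton cycle.
\end{minipage}
\end{center}

\section{Introduction}

We look for eigenvalue conditions for Hamilton cycles and paths that are best
possible and also apply to sparse graphs. A graph with a spanning cycle is
\emph{Hamiltonian}, and one with a spanning path is \emph{traceable}. A
bipartite graph is \emph{balanced} if its parts have the same size, and
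\emph{nearly balanced} if their sizes differ by one. We write $\delta(G)$ for
the minimum degree, $\mu(G)$ for the largest Laplacian eigenvalue, and $a(G)$
for the second smallest one, the \emph{algebraic connectivity}. If $G$ is
bipartite, then $\mu(G)$ equals the signless Laplacian spectral radius $q(G)$.

The model for our results is the following theorem.

\begin{theorem}[Dirac \cite{D}]
A graph $G$ on $n\geq3$ vertices with $\delta(G)\geq n/2$ is Hamiltonian.
\end{theorem}

For smaller minimum degrees, Erd\H{o}s \cite{E} found how many edges force a
Hamilton cycle, and Moon and Moser \cite{MM} did the same for balanced
bipartite graphs. Their extremal graph $B_n^k$ is $K_{n,n}$ with the edges of
a $K_{k,n-k}$ removed. Following Fiedler and Nikiforov \cite{FN}, Li and Ning
proved spectral versions of these results for cycles \cite{LN1} and for paths
in bipartite graphs \cite{LN2}. Liu, Ning and Wang \cite{LNW} and Hu \cite{Hu}
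have recently removed restrictions on the order. A typical statement is the
following.

\begin{theorem}[Li and Ning \cite{LN1} for $n\geq(k+1)^2$; Hu \cite{Hu}]
Let $G$ be a balanced bipartite graph on $2n$ vertices with
$\delta(G)\geq k$, where $1\leq k\leq n/2$. If $q(G)\geq q(B_n^k)$, then $G$
is Hamiltonian or $G=B_n^k$.
\end{theorem}

Such conditions are sharp, but only dense graphs satisfy them. A second line
of work reaches sparse graphs by asking that the nontrivial eigenvalues lie
close together. It includes the theorems of Krivelevich and Sudakov \cite{KS}
for regular graphs and of Butler and Chung \cite{BC} for general graphs.
Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS}
proved that a $d$-regular graph is Hamiltonian if its nontrivial adjacency
eigenvalues are at most $d/C$ in absolute value. Using their work, Ma, Tang,
Wang and Zheng \cite{MTWZ} confirmed a conjecture of Gu: there is a constant
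$c<1$ such that $a(G)/\mu(G)\geq c$ forces a Hamilton cycle. Their $c$ is
close to $1$, whereas the ratio $1/2$ already forces a perfect matching in
graphs of even order \cite{BH} and forces $1$-toughness \cite{GH}.

For regular graphs of larger degree, less is needed. Brada\v{c} and Janzer
\cite{BJ} proved Hamiltonicity for $d$-regular graphs with edge expansion
$\gamma d$ and $d\geq(\gamma^{-1}\log n)^C$ that are bipartite or far from
bipartite. M\"uyesser \cite{Mu} proved it when the nontrivial eigenvalues are
at most $(1-\gamma)d$ in absolute value and $d\gg\gamma^{-6}\log^3n$. Both
results need regularity, and a spectral gap that is at least a power of $d$.

This leaves two extremal problems.

\begin{problem}
How small can $\mu(G)$ be, in terms of $\delta(G)$ and $a(G)$, if $G$ is not
Hamiltonian, or not traceable?
\end{problem}

\begin{problem}
How small can $q(G)$ be, in terms of $\delta(G)$ and $a(G)$, if $G$ is a
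non-Hamiltonian balanced bipartite graph, or a non-traceable nearly balanced
one?
\end{problem}

We give best possible bounds for the first problem when $a(G)$ is at least
polylogarithmic in the order, and asymptotically best possible bounds for the
second. They are stated in Section 2. In Section 3 we use the eigenvalues to
construct fractional perfect matchings with small weights and no small cuts.
In Section 4 we show that the support of such a matching is Hamiltonian.
Section 5 contains the proofs of the main theorems, and Section 6 discusses
what remains open.

\section{Main theorems}

\subsection{Notation}

Logarithms are natural, $x_+=\max\{x,0\}$, and $1\pm\eta$ denotes a number in
$[1-\eta,1+\eta]$. In the proofs, graphs carry nonnegative edge weights $w$.
Degrees are then weighted degrees, and the Laplacian $L$ is given by
$f^TLf=\sum_{uv}w(uv)(f(u)-f(v))^2$. We write $w(S)$ for the weight inside a
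vertex set $S$, $w(S,T)$ for the weight between disjoint sets, and
$w(\partial S)$ for the weight leaving $S$. The indicator vector of $S$ shows
that
\begin{equation}\label{cut}
w(\partial S)\geq a(G)|S|/2\qquad\text{if }|S|\leq|V(G)|/2 .
\end{equation}

A \emph{line} of a matrix $W$ is a row or a column. The submatrix with rows
$S$ and columns $T$ is $W[S,T]$, and $W(S,T)$ is the sum of its entries. The
second largest singular value is $\sigma_2(W)$; it does not increase on
passing to a submatrix. We identify a symmetric doubly stochastic matrix with
zero diagonal with a weighted graph in which all degrees are $1$.

\subsection{Main results}

In the following theorems $C$ is a sufficiently large absolute constant and
$n\geq3$. Our main result is

\begin{theorem}\label{main}
Let $G$ be a graph on $n$ vertices with $a(G)\geq(\log n)^C$. If
$$\delta(G)\geq\mu(G)/2,$$ then $G$ is Hamiltonian.
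\end{theorem}

Since $\mu(G)\leq n$, every graph in Dirac's theorem satisfies
$\delta(G)\geq\mu(G)/2$. So does every regular graph.

\begin{theorem}\label{regular}
Let $G$ be a $d$-regular graph on $n$ vertices with second largest adjacency
eigenvalue $\lambda_2$. If $\lambda_2\leq d-(\log n)^C$, then $G$ is
Hamiltonian.
\end{theorem}

\begin{theorem}\label{ratio}
Let $G$ be a graph on $n$ vertices with $\delta(G)\geq(\log n)^C$. If
$a(G)/\mu(G)\geq1/2$, then $G$ is Hamiltonian.
\end{theorem}

\begin{theorem}\label{paths}
Let $G$ be a graph on $n$ vertices with $a(G)\geq(\log n)^C$, and let $t$ be
an integer with $1\leq t\leq n$. If $\delta(G)\geq\frac{n-t}{2n}\mu(G)$, then
$V(G)$ can be covered by at most $t$ disjoint paths.
\end{theorem}

\begin{remark}
For $k<n/2$, the graph $K_{k,n-k}$ has $\delta=a=k$ and $\mu=n$. It is not
Hamiltonian, and $n-2k$ paths are needed to cover it. Thus Theorem
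\ref{paths} is sharp. Taking $n=2k+1$ shows that Theorem \ref{main} fails for
$\delta=(\mu-1)/2$ and that the constant $1/2$ in Theorem \ref{ratio} cannot
be lowered.
\end{remark}

\begin{remark}
The gap in Theorem \ref{regular} does not grow with $d$, and nothing is
assumed about the least eigenvalue. By Cheeger's inequality, the theorem
contains the conjecture in \cite{BJ} that the result quoted above extends to
graphs that are close to bipartite.
\end{remark}

A bipartite graph always has $q(G)\geq2\delta(G)$. If its parts are balanced,
a larger $q(G)$ can be allowed. Let $0<\gamma\leq1/2$, and consider the
condition
\begin{equation}\label{bip}
(x-a(G))(q(G)-x)\leq(1-\gamma)x^2\qquad\text{for all real }x\geq k .
\end{equation}

\begin{theorem}\label{balanced}
Let $G$ be a balanced bipartite graph on $2n$ vertices with
$\delta(G)\geq k\geq(\gamma^{-1}\log n)^C$. If \eqref{bip} holds, then $G$ is
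Hamiltonian, and every perfect matching of $G$ lies in a Hamilton cycle.
\end{theorem}

\begin{theorem}\label{nearly}
Let $G$ be a nearly balanced bipartite graph on $2n-1$ vertices with
$\delta(G)\geq k\geq(\gamma^{-1}\log n)^C$. If \eqref{bip} holds, then $G$ is
traceable.
\end{theorem}

\begin{remark}
The maximum of $(x-a)(q-x)/x^2$ over $x>0$ is $(q-a)^2/(4aq)$. So \eqref{bip}
holds with a fixed $\gamma>0$ whenever $q(G)/a(G)$ is at most a constant
smaller than $3+2\sqrt2$.

One cannot take $\gamma=0$. Let $X_1,Y_1,X_2,Y_2$ be sets of size $k$. Join
$X_i$ completely to $Y_i$, and put a $j$-regular bipartite graph between
$Y_1$ and $X_2$, where $1\leq j\leq k$. Deleting $Y_1$ leaves $k+1$
components, so the graph is not Hamiltonian. Vectors constant on the four
sets give the Laplacian eigenvalues $0$, $2k$ and $k+j\pm\sqrt{k^2+j^2}$, and
all other eigenvalues lie in $[k,k+2j]$. Hence
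$$(x-a)(q-x)=x^2-2(x-k)(x-j)\leq x^2\qquad(x\geq k).$$
For $j=k$ this is Moon and Moser's graph $B_{2k}^k$, and $q/a=3+2\sqrt2$.
Deleting a vertex of $X_2$ from it gives a non-traceable nearly balanced
graph with $q/a\to3+2\sqrt2$.
\end{remark}

\section{Spectral inequalities}

We use three known results. The first is a form of the max-flow min-cut
theorem.

\begin{theorem}[Gale \cite{Ga}]\label{gale}
Let $W$ be a nonnegative $X\times Y$ matrix and let $b\geq0$ be a function on
$X\cup Y$ with $b(X)=b(Y)$. There is a matrix $0\leq P\leq W$ with line sums
$b$ if and only if $b(S)-b(Y\setminus T)\leq W(S,T)$ for all $S\subseteq X$
and $T\subseteq Y$.
\end{theorem}

\begin{theorem}[Tropp \cite{T}]\label{tropp}
Let $X_i$ be independent positive semidefinite matrices of order at most $n$,
with $\|X_i\|\leq\xi$ and $\|\sum\E X_i\|\leq m$. For $0<\tau<1$,
$$\Pr\big(\|\textstyle\sum X_i\|>(1+\tau)m\big)\leq n\exp(-\tau^2m/(3\xi)).$$
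\end{theorem}

\begin{theorem}[Cheeger's inequality, see \cite{Ch}]\label{cheeger}
Suppose that every cut of a weighted graph has weight at least $\phi$ times
the smaller of the degree sums of its two sides. Then the second smallest
eigenvalue of the normalized Laplacian is at least $\phi^2/2$.
\end{theorem}

The hypothesis $\delta\geq\mu/2$ enters through the next lemma. Some edges
may lie in no fractional perfect matching, but every cut can keep a fair
share of its weight.

\begin{lemma}\label{frac}
Let $G$ be a weighted graph on $n$ vertices with $\delta(G)\geq1$ and
$\mu(G)\leq2$. There is a symmetric doubly stochastic matrix $P\leq3w$ such
that
$$P(\partial S)\geq\frac{w(\partial S)}{80\log 2n}\qquad
\text{whenever }w(\partial S)\geq1 .$$
\end{lemma}

\begin{proof}
Let $\pi$ be a probability distribution on the sets $S$ with
$w(\partial S)\geq1$. For an edge $e$ put
$d_e=\sum_{S:e\in\partial S}\pi_S/w(\partial S)$. Then $0\leq d_e\leq1$ and
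$\sum w_ed_e=1$. By the minimax theorem, it suffices to find for each $\pi$ a
symmetric doubly stochastic $P\leq3w$ with $\sum P_ed_e\geq1/(80\log2n)$.

Choose $\Delta>0$ to maximize $M=\Delta\, w(F)$, where $F$ is the set of
edges with $d_e\geq\Delta$ and $w(F)$ is its weight. All degrees are at most
$\mu(G)\leq2$, so the total weight is at most $n$. Hence
$$1=\int_0^1w\{e:d_e\geq x\}\,dx\leq\tfrac12+M\log2n,$$
and $M\geq1/(2\log2n)$. By linear programming duality it now suffices to
prove that
$$\Phi(y):=\sum_vy_v+3\sum_ew_e(d_e-s_e)_+\geq M/40$$
for all $y\in\mathbb{R}^V$, where $s_{uv}=y_u+y_v$.

For $t>0$ let $R=\{v:y_v>t\}$ and $I=\{v:y_v<-t\}$, let $U$ consist of the
other vertices, and put $f=\one_R-\one_I$. Set
$$h=2w(I)+w(I,U),\qquad D_t=|R|-|I|+2h .$$
We have $y=\int_0^\infty f\,dt$, and for each $t$ the number $f(u)+f(v)$ is
zero or has the sign of $s_{uv}$. If $0\leq z\leq w$, then
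$3w_e(d_e-s_e)_+\geq2w_e(-s_e)_++z_e(d_e-(s_e)_+)$. Therefore
$$\Phi(y)\geq\sum_ez_ed_e+\int_0^\infty\big(D_t-2z(R)-z(R,U)\big)\,dt .$$
We shall find $z$ with $\sum z_ed_e\geq M/40$ for which the integrand is
nonnegative.

Let $\sigma\in\{-1,1\}^V$, and let $w_\sigma$ be the restriction of $w$ to
the edges whose ends have different signs. Apply $\mu(G)\leq2$ to the vector
$(\sigma_vf(v))_v$. This gives
$$4w(I,R)-4w_\sigma(I,R)+4w_\sigma(R)+w(R,U)\leq2|I|+2|R| .$$
Since $\delta(G)\geq1$, we have $w(I,R)\geq|I|-h$, and so
\begin{equation}\label{key}
D_t\geq2w_\sigma(R)-2w_\sigma(I,R)+w(R,U)/2 .
\end{equation}
In particular, constant $\sigma$ gives $D_t\geq w(R,U)/2$.

Put $c_{uv}=\min\{y_u,y_v\}$ and $E_0=\{e:c_e\leq0\}$. No edge of $E_0$ lies
inside $R$. If $\sum_{E_0}w_ed_e\geq M/20$, take $z=w/2$ on $E_0$ and $z=0$
elsewhere.

Suppose that $\sum_{E_0}w_ed_e<M/20$. Start with constant signs and,
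independently for each $S$, reverse the signs on $S$ a Poisson number of
times with mean $\pi_S/(\Delta w(\partial S))$. The ends of $e$ get different
signs with probability $(1-\exp(-2d_e/\Delta))/2$. This is at most
$d_e/\Delta$, and it is at least $2/5$ for $e\in F$. Let $t^*$ be a weighted
median of $c_e$ on $F$. For $0<t<t^*$, at least half the weight of $F$ lies
inside $R$. All edges between $I$ and $R$ belong to $E_0$. Taking
expectations in \eqref{key} yields
$$D_t\geq\tfrac25w(F)-\frac{M}{10\Delta}=\tfrac3{10}w(F)\qquad(0<t<t^*).$$
Take $z=w/20$ on $\{e\in F:c_e\leq t^*\}$ and $z=0$ elsewhere. Then
$\sum z_ed_e\geq M/40$ and $z(R,U)\leq D_t/10$. Moreover $2z(R)\leq D_t/3$
for $t<t^*$, and $z(R)=0$ for $t\geq t^*$.
\end{proof}

\begin{lemma}\label{fracbip}
Let $G$ be a weighted bipartite graph with parts $X,Y$ of size $n$, with
$q(G)=2$ and $\delta(G)\geq k$, that satisfies \eqref{bip}. There is a doubly
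stochastic $X\times Y$ matrix $P\leq9\gamma^{-2}w$ with
$\sigma_2(P)\leq1-\gamma^2/8$.
\end{lemma}

\begin{proof}
Write $a=a(G)$. The vector $\one_X-\one_Y$ shows that $q(G)\geq2\delta(G)$.
So we may put $x=1$ in \eqref{bip}, and obtain $a\geq\gamma$. Let
$b(v)=1-\gamma d(v)/8$. We verify the condition of Theorem \ref{gale} for $b$
and $8\gamma^{-2}w$.

Let $S\subseteq X$ and $T\subseteq Y$ have sizes $s$ and $t$. Put
$S'=X\setminus S$, $T'=Y\setminus T$, $h=w(S,T)$, $m=\min\{s,t\}$ and
$r=n-s-t\geq-m$. As degrees are at most $2$,
$$b(S)-b(T')=-r+\tfrac\gamma8\big(w(S',T')-h\big)\leq-r+\tfrac\gamma4(m+r).$$
This is at most $m$, and it is at most $0$ if $r\geq\gamma m/2$. So it
suffices to prove $h\geq\gamma^2m/8$ when $r<\gamma m/2$. In this case $m>0$.
Let
$$f=\frac{\one_S}{s}-\frac{\one_T}{t},\qquad
g=\frac{\one_{S\cup T'}}{2s+r}-\frac{\one_{S'\cup T}}{2t+r},$$
and put $A=\|f\|^2$ and $B=\|g\|^2$. Then $f\perp\one$,
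$\langle f,g\rangle=B$, $f^TLg=hAB$ and $A/B\leq2+\gamma/2$. The Rayleigh
quotient $x=f^TLf/A$ is at least $\max\{k,a\}$. Since $(L-aI)(2I-L)$ is
positive semidefinite on $\one^\perp$,
$$\|Lf-xf\|^2\leq(x-a)(2-x)A\leq(1-\gamma)x^2A .$$
The vector $Lf-xf$ is orthogonal to $f$, so
$$B(x-hA)=\big\langle xf-Lf,\,g-\tfrac BAf\big\rangle
\leq Bx\sqrt{(1-\gamma)(A/B-1)}\leq Bx(1-\gamma/4).$$
Thus $hA\geq\gamma^2/4$, and $A\leq2/m$ gives $h\geq\gamma^2m/8$.

Add $\gamma w/8$ to the matrix supplied by Theorem \ref{gale}, and call the
result $P$. It is doubly stochastic. As a weighted bipartite graph it has
algebraic connectivity $1-\sigma_2(P)$, and this is at least $\gamma a/8$.
\end{proof}

\begin{lemma}\label{exact}
Let $W$ be a nonnegative $N\times N$ matrix with line sums $1\pm\eta$ and
$\sigma_2(W)\leq1-\gamma$, where $0<\gamma\leq1$ and $\eta\leq\gamma^2/20$.
There is a doubly stochastic $P\leq2W$ with $\sigma_2(P)\leq1-\gamma/2$.
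\end{lemma}

\begin{proof}
By Weyl's inequality, the bipartite graph of $W$ has algebraic connectivity
at least $\gamma-\eta\geq\gamma/2$. Let $S$ be a set of rows and $T$ a set of
columns, say with $|S|\leq|T|$, and put $Z=S\cup T^c$. By \eqref{cut},
$W(S,T)+W(S^c,T^c)\geq\gamma|Z|/4$. With $\kappa=1+4\eta/\gamma$ we get
$$|S|-|T^c|\leq W(S,T)-W(S^c,T^c)+\eta|Z|\leq\kappa W(S,T).$$
Theorem \ref{gale} gives a doubly stochastic $P\leq\kappa W$. The norm of the
nonnegative matrix $\kappa W-P$ is at most its largest line sum. Hence
$\sigma_2(P)\leq\kappa(1-\gamma)+\kappa(1+\eta)-1\leq1-\gamma/2$.
\end{proof}

\begin{lemma}\label{sample}
Let $Z$ be a matrix with at most $n$ rows whose columns $z_y$ satisfy
$\|z_y\|^2\leq\xi$. Keep each column $y$ independently with probability
$b_y$, and call the resulting matrix $Z'$. If
$\sigma_2(Z\diag(b)^{1/2})\leq\theta$, where $1/2\leq\theta\leq1$, then for
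$0<\tau<1$,
$$\Pr\big(\sigma_2(Z')>\theta+\tau\big)\leq n\exp(-\tau^2/(12\xi)).$$
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection onto the orthogonal complement of a first left
singular vector of $Z\diag(b)^{1/2}$. Then $\sigma_2(Z')\leq\|\Pi Z'\|$.
Apply Theorem \ref{tropp}, with $m=\theta^2$, to the sum of
$(\Pi z_y)(\Pi z_y)^T$ over the kept columns.
\end{proof}

\section{Structural lemmas}

Besides Chernoff's bound we need Freedman's inequality \cite{F}: if a
martingale has increments at most $1$ in absolute value and total conditional
variance at most $V$, then it deviates from its mean by $s$ or more with
probability at most $2\exp(-s^2/(2V+s))$. We also need to count cuts.

\begin{theorem}[Karger \cite{K}]\label{karger}
If every cut of a weighted graph on $M$ vertices has weight at least
$\lambda>0$, then for each positive integer $t$ at most $M^{2t}$ cuts have
weight at most $t\lambda$.
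\end{theorem}

If one cut is allowed to be lighter than $\lambda$, we add an edge of weight
$\lambda$ across it and obtain the bound $M^{2t+2}$. So if $M\leq3n$ and all
cuts but at most one have weight at least $\lambda$, then
\begin{equation}\label{count}
\sum_{\text{cuts of weight }c\geq\lambda}\exp\big(-(c/\lambda)\log^2n\big)
=n^{-\omega(1)} .
\end{equation}

\begin{lemma}\label{hit}
Let $\xi$ be an integer-valued function of $M$ independent random variables
that changes by at most $1$ when one variable is changed. If $j$ is an
integer with $|\E\xi-j|\leq1/2$, then $\Pr(\xi=j)\geq1/(4(M+1)^3)$.
\end{lemma}

\begin{proof}
We have $|\xi-j|\leq M$. By Markov's inequality applied to $M\pm(\xi-j)$,
each of the events $\xi\leq j$ and $\xi\geq j$ has probability at least
$1/(2M+2)$. Take two independent samples, and pass from the first to the
second by changing one variable at a time. All $M+1$ samples so obtained have
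the original distribution. If $\xi\leq j$ in the first and $\xi\geq j$ in the
last, then $\xi=j$ in one of them.
\end{proof}

We first treat a doubly stochastic matrix $P$ with a good spectral gap. Let
its rows and columns be indexed by a set $V$ of size $N\geq3$. Suppose that
its entries are at most $\varepsilon$ and that $\sigma_2(P)\leq1-\gamma$,
where $0<\gamma\leq1/2$. We view the support of $P$ as a digraph. Put
$\ell=\lceil\gamma^{-1}\log2N\rceil$. The \emph{load} of $Z\subseteq V$ is
the maximum of $P(v,Z)$ and $P(Z,v)$ over all $v\in V$.

\begin{lemma}\label{link}
Let $Z$ have load at most $\beta$, where
$\varepsilon\log N\leq\beta\leq1/(2000\ell^2)$. Let $(x_j,y_j)$ be pairs of
vertices of $Z$, with the $x_j$ distinct and the $y_j$ distinct. Suppose that
we ask for a walk from $x_j$ to $y_j$ for each $j$, where either all walks
are to be directed, each of a prescribed length $4\ell$ or $4\ell+1$, or all
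are to have length $4\ell$ and go alternately forwards and backwards. Then
the walks can be chosen so that their inner vertices are all distinct, lie
outside $Z$, and form a set of load at most $60\ell\beta$.
\end{lemma}

\begin{proof}
For one pair, choose $x_j=v_0,v_1,\dots,v_k=y_j$ with probability
proportional to $\prod_tP_t(v_{t-1},v_t)$, where $P_t$ is $P$ or $P^T$ as
required. A product of at least $\ell$ such matrices has all entries in
$[1/(2N),3/(2N)]$. So if $t-s\geq\ell$, the joint law of $(v_0,\dots,v_s)$
and $(v_k,\dots,v_t)$ is at most three times that of two independent
unconditioned walks from $x_j$ and $y_j$. This has three consequences.
\begin{itemize}
\item Each inner vertex lies in a given set of load $\lambda$ with
probability at most $3\lambda$.
\item Two inner vertices $v_s,v_t$ coincide with probability at most
$3\varepsilon$, since one of the intervals $[0,s],[s,t],[t,k]$ has length at
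least $\ell$.
\item Summed over all $j$, the expected number of inner visits to a given
vertex is at most $12\ell\beta$. Indeed, the laws of the unconditioned walks
from the $x_j$ (or from the $y_j$) sum to at most $\beta$ at each vertex
after one step, and doubly stochastic steps preserve this bound.
\end{itemize}

Choose the walks one by one, conditioning each to have distinct inner
vertices outside $Z$ and outside the earlier walks. Stop if the load of the
inner vertices exceeds $60\ell\beta$. Until then, the excluded event has
probability at most
$4\ell\cdot3\cdot61\ell\beta+8\ell^2\cdot3\varepsilon<1/2$. So each of the
$2N$ sums that define the load grows by increments in $[0,4\ell\varepsilon]$
whose conditional means add up to at most $24\ell\beta$. By the exponential
moment method, it exceeds $60\ell\beta$ with probability at most
$\exp((24(e-1)-60)\beta/(4\varepsilon))\leq N^{-4}$. Thus with positive
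probability we never stop early.
\end{proof}

Call a balanced bipartite graph with parts $X,Y$ \emph{cyclic} if, for every
bijection $\psi:Y\to X$, it has a perfect matching $\nu:X\to Y$ such that the
permutation $\psi\nu$ is a single cycle. The next lemma is a directed,
weighted form of M\"uyesser's theorem \cite{Mu}, and we follow his strategy.
It combines matchings between random layers, as in \cite{FHMV}, with a
variant of the sorting network method \cite{HMMP}.

\begin{lemma}\label{cyclic}
There is a constant $C_0$ with the following property. If $P$ is as above and
$\varepsilon=(\gamma/\log N)^{C_0}$, then the bipartite graph of $P$ is
cyclic.
\end{lemma}

\begin{proof}
Permuting columns does not affect the hypotheses, so it suffices to find a
directed Hamilton cycle in the support of $P$. Put $\theta=1-\gamma$,
$\tau=\gamma^2/300$, $m=\lfloor10^{-6}\tau N/\ell^3\rfloor$ and $p=m/N$. As
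$N\geq1/\varepsilon$ and $C_0$ is large, $m$ is large and $\varepsilon/p$ is
much smaller than $\tau^2/\log N$.

\emph{Random layers.} Call an $m$-set $S$ \emph{typical} if $P(v,S)$ and
$P(S,v)$ equal $(1\pm3\tau)p$ for all $v$, and both $P[S,V]$ and $P[V,S]$
have $\sigma_2\leq(\theta+3\tau)\sqrt p$. Fix a typical set $S$, if one is
given, and a set $F$ whose complement has load at most $\tau$; then
$|F|\geq(1-\tau)N$. A uniformly random $m$-subset $T$ of $F$ satisfies the
following with probability at least $1-N^{-5}$:
\begin{equation}\label{layer}
T\text{ is typical, and }
\sigma_2(P[S,T]),\ \sigma_2(P[T,S])\leq(\theta+5\tau)p .
\end{equation}
To see this, first include each vertex of $F$ independently with probability
$m/|F|$. Apply Chernoff's bound to the line sums. Apply Lemma \ref{sample} to
$P[V,F]/\sqrt p$, to $P[S,F]/p$, and to their analogues for $P^T$, with
$\xi=2\varepsilon/p$. The failure probability is at most $N^{-10}$. Then
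condition on $|T|=m$, using Lemma \ref{hit}. By Lemma \ref{exact},
\eqref{layer} implies that there are perfect matchings from $S$ to $T$ and
from $T$ to $S$.

\emph{Crossings.} Choose disjoint typical sets $V_{\rm in},V_{\rm out},V_0$.
Apply Lemma \ref{link} to their union, with $\beta=6p$, to get $m-1$ disjoint
alternating cycles of length $4\ell$, each through one vertex of $V_0$. With
$r=2\ell$, such a cycle has arcs $x_iy_i$ and $x_iy_{i+1}$ for
$1\leq i\leq r$, where $y_{r+1}=y_1$. We shall add a directed path from $y_i$
to $x_{i-2}$ for $3\leq i\leq r$, and call the result a \emph{crossing}. Its
inputs are $x_r,x_{r-1}$ and its outputs are $y_2,y_1$. Using the arcs
$x_iy_i$, the crossing is covered by two disjoint paths, from $x_r$ to $y_2$
and from $x_{r-1}$ to $y_1$. Using the arcs $x_iy_{i+1}$, it is covered by
disjoint paths from $x_r$ to $y_1$ and from $x_{r-1}$ to $y_2$.

We also add a directed path from one output of each crossing, except the
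last, to one input of the next. Finally, we join $V_{\rm in}$ to the $m$
remaining inputs, and the $m$ remaining outputs to $V_{\rm out}$, by directed
paths. A second application of Lemma \ref{link}, with $\beta=366\ell p$,
gives all these paths at once. We choose their lengths so that the set $F$ of
unused vertices has size divisible by $m$. The complement of $F$ has load at
most $61\ell\cdot366\ell p\leq\tau/2$.

\emph{Closing the cycle.} Partition $F$ at random into $m$-sets
$V_1,\dots,V_s$. By \eqref{layer}, with positive probability there is a
perfect matching from each of $V_{\rm out},V_1,\dots,V_s,V_{\rm in}$ to the
next. Now all vertices outside the crossings lie on disjoint paths from
outputs to inputs. These paths define a connected digraph on the crossings in
which all indegrees and outdegrees are $2$. Take an Euler tour of it. Each
crossing can realize either pairing of its inputs with its outputs, so the
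tour yields a Hamilton cycle.
\end{proof}

The proof of the next lemma uses a standard extremal choice, in the manner of
Koml\'os and Szemer\'edi \cite{KSz}.

\begin{lemma}\label{piece}
Let $H$ be a weighted bipartite graph on $s$ vertices with total weight at
least $3\tau s>0$, where $s\leq2n$ and $n\geq2$. Then $H$ has a subgraph $J$
with minimum degree at least $\tau$ whose normalized matrix
$\big(w(xy)/\sqrt{d_J(x)d_J(y)}\big)$ has
$\sigma_2\leq1-1/(50\log^22n)$.
\end{lemma}

\begin{proof}
Put $\alpha=1/\log2n$. Choose $U$ to maximize $w(U)/|U|^{1+\alpha}$, and let
$J=H[U]$ and $r=w(U)/|U|$. Then $r\geq3\tau(2n)^{-\alpha}>\tau$. Comparing
$U$ with $U\setminus\{v\}$ gives $d_J(v)\geq r$. Let $S\subseteq U$ with
$x=|S|/|U|\leq1/2$. By maximality, $w(S)\leq r|S|$ and
$$w(S,U\setminus S)\geq w(U)\big(1-x^{1+\alpha}-(1-x)^{1+\alpha}\big)
\geq r|S|(1-2^{-\alpha})\geq\alpha r|S|/2 .$$
So this cut has at least $\alpha/5$ times the degree sum of $S$ in $J$, and
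Theorem \ref{cheeger} applies.
\end{proof}

We come to the main structural result, which assumes no spectral gap.

\begin{theorem}\label{struct}
There is a constant $C_1$ such that the following holds for large $n$. Let
$P$ be a symmetric doubly stochastic matrix on an $n$-set $V$, with zero
diagonal and entries at most $\varepsilon=(\log n)^{-C_1}$. If
$$P(\partial S)\geq\min\{|S|/2,\ (\log n)^{21}\}\qquad
\text{whenever }|S|\leq n/2,$$ then the support of $P$ has a Hamilton cycle.
\end{theorem}

We split $P$ into expanding pieces and a sparse remainder. The remainder
cannot be ignored: it may contain all edges at some vertices and all
connections between the pieces. We thin it to a forest and round along the
forest by independent choices. Combining cut counting with flows to repair a
random rounding is an idea used by Asadpour et al.\ \cite{AGMOS} for the
travelling salesman problem.

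\begin{proof}
Put $z=\log n$ and
$$K=z^{21},\quad\gamma=\frac1{50\log^22n},\quad\rho=z^{-5},\quad
\beta=z^{-22},\quad\tau=z^{-48},\quad\theta=24\tau .$$
``With high probability'' means with probability $1-n^{-\omega(1)}$.

\medskip\noindent\emph{Step 1. Pieces and the network.}
Give each vertex $v$ two \emph{ports}, $v^+$ and $v^-$, of sign $+1$ and
$-1$. We call them \emph{mates}. Join $u^+$ to $v^-$ with weight $P(u,v)$. A
perfect matching of ports corresponds to a spanning union of directed cycles.

Take a maximal family $\cJ$ of edge-disjoint subgraphs of the port graph that
satisfy the conclusion of Lemma \ref{piece}. We call them \emph{pieces}, and
call all other edges \emph{loose}. Each piece has total weight at least
$\tau^2/\varepsilon\geq z^{22}$, so $|\cJ|\leq n$. Any $s$ ports span loose
weight less than $3\tau s$. Hence every nonempty $S\subseteq V$ has a vertex
whose two ports send loose weight at most $12\tau$ to the ports of $S$. By
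removing such vertices one at a time, we order $V$ from lowest to highest so
that the loose edges from any vertex to higher vertices have total weight at
most $12\tau$.

Form a network $\cN$ whose nodes are the ports and the pieces. It contains
the loose edges, and an edge of weight $d_J(x)$ between each piece $J$ and
each port $x$ of $J$. Direct all edges away from positive ports and towards
negative ports. The weights form a flow in which a port $x$ has net outflow
$\sgn(x)$ and a piece has net outflow $0$.

For a set $\cS$ of nodes, let $c(\cS)$ be the weight of the edges with
exactly one end in $\cS$. We say that $\cS$ \emph{splits} $v$ if it contains
exactly one port of $v$. The \emph{trace} of $\cS$ is $\cS\cap\cJ$. A set
$Z\subseteq\cJ$ is \emph{proper} if $Z\neq\emptyset,\cJ$.

\begin{claim}\label{cuts}
(a) If $\cS$ has proper trace and $c(\cS)<K$, then $\cS$ splits more than
$n-4K$ vertices.\\
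(b) Up to complementation, at most one proper set is the trace of some $\cS$
with $c(\cS)<K/2$.\\
(c) At most one cut of $\cN$ has weight less than $1/8$.
\end{claim}

Let $S_1$ and $S_0$ be the sets of vertices with two ports and with no port
in $\cS$. The ports in $\cS$ define a cut of the port graph of weight at most
$c(\cS)$, because each cut edge of a piece $J$ has an end separated from the
node $J$. Since $P$ is symmetric, it follows that
$P(\partial S_i)\leq c(\cS)$ for $i=0,1$.

In (a), each $S_i$ therefore has size less than $2K$ or more than $n-2K$.
Both sides of the cut contain a piece, and hence at least $z^{22}-K>4K$
ports. So $|S_i|<2K$, which proves (a). If two sets contradicted (b), their
symmetric difference would satisfy the hypothesis of (a) but split fewer than
$8K$ vertices. For (c), a cut with $c(\cS)<1/4$ has
$S_i\in\{\emptyset,V\}$. If $S_i=V$, then one side consists of pieces only
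and $c(\cS)\geq z^{22}$. So such a cut splits every vertex, and the
symmetric difference argument applies again. This proves the claim.

We call the set in (b) and its complement \emph{exceptional}, if they exist.

\medskip\noindent\emph{Step 2. Thinning to a forest.}
Independently, each vertex keeps at most one of its loose edges to higher
vertices, keeping an edge of weight $w$ with probability $w/\theta$. A kept
edge gets weight $\theta$, and all other loose edges are deleted. The higher
end of a kept edge is the \emph{parent} of the lower end. This defines a
forest on the vertices and a forest on the ports, and at most one port of
each vertex has a parent. A vertex has a parent with probability at most
$1/2$, so with high probability all depths are less than $z^2$. The depth of
a port means that of its vertex.

Fix $\cS$ and write $c=c(\cS)$. The weight leaving $\cS$ keeps its
expectation, and each vertex contributes at most $\theta$ to its random part.
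So it changes by more than $\beta(c+1)$ with probability at most
$2\exp(-\beta^2(c+1)/(3\theta))=2\exp(-z^4(c+1)/72)$. By Claim \ref{cuts}(c)
and \eqref{count}, with high probability this happens for no $\cS$. We fix
such an outcome.

The \emph{options} of a port $x$ are its children and the pieces containing
it. The cut around $x$ shows that the edges to its options have total weight
$1\pm3\beta$. Normalize these weights to a probability distribution
$p(x,\cdot)$. Then $p(x,J)=(1\pm4\beta)d_J(x)$, and $p(x,y)\leq2\theta$ for
each child $y$.

\medskip\noindent\emph{Step 3. Random choices.}
Each port $x$ draws two options $o(x)$ and $o'(x)$ from $p(x,\cdot)$, and is
\emph{marked} with probability $\rho$. All these choices are independent. A
port is \emph{picked} if it is one of the two options drawn by its parent,
which has probability at most $4\theta$. A vertex is picked if one of its
ports is.

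The function $o$ determines an \emph{assignment}, from the highest vertex
down: a port $x$ that has not been taken by its parent takes $o(x)$. In the
end every port is either matched along a loose edge or assigned to a piece.
The edge from $x$ to an option $y$ is used with probability $m(x,y)$, where
$(1-2\theta)p(x,y)\leq m(x,y)\leq p(x,y)$. By Step 2, for every $\cS$,
\begin{equation}\label{close}
\begin{minipage}{0.8\textwidth}
the $m$-weights leaving and entering $\cS$ differ from the original weights
by $O(\beta(c(\cS)+1))$.
\end{minipage}
\end{equation}

\begin{claim}\label{many}
Attach to each port an event determined by the choices at that port and its
descendants. Suppose that the probabilities of these events sum to
$M\geq z^{10}$. With probability at least $1-\exp(-Mz^{-3})$, at least
$Mz^{-3}$ of the events occur at ports that are not picked. The same holds
with vertices in place of ports.
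\end{claim}

Choose a depth that contributes at least $M/(2z^2)$ to the sum. The events at
this depth are independent, so at least $M/(4z^2)$ of them occur, except with
probability $\exp(-\Omega(M/z^2))$. Now expose the choices of the parents.
They are independent, each parent port picks at most two children, and each
child is picked with probability at most $4\theta$. By Chernoff's bound,
fewer than half of the occurring events are lost, with an exceptional
probability of the same form. This proves the claim.

\medskip\noindent\emph{Step 4. Balancing the pieces.}
For a port $x$, let $\fin(x)$ be the piece at which the sequence
$x,o(x),o(o(x)),\dots$ stops, and put $\fin(J)=J$. For $Z\subseteq\cJ$, let
$I(Z)$ be the sum of the signs of the ports assigned to pieces in $Z$. The
edges $xo(x)$ between ports form disjoint paths. On each path the ports are
matched in consecutive pairs from the top, and the last one is assigned to a
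piece if it is left over. Therefore
\begin{equation}\label{imb}
I(Z)=\sum_{x:\ \fin(x)\in Z}\sgn(x).
\end{equation}
Signs alternate along each path, so changing one value $o(x)$ changes $I(Z)$
by at most $1$. If $\cS$ has trace $Z$, then the net number of used edges
leaving $\cS$ is $\sum_{x\in\cS\setminus\cJ}\sgn(x)-I(Z)$. Comparing with the
original flow by \eqref{close}, we obtain
\begin{equation}\label{mean}
|\E I(Z)|=O(\beta(c(\cS)+1)).
\end{equation}
If $Z$ is exceptional, this gives $|\E I(Z)|=O(\beta K)<1/2$. By Lemma
\ref{hit},
\begin{equation}\label{zero}
\Pr\big(I(Z)=0\text{ for every exceptional }Z\big)\geq n^{-4}.
\end{equation}

Now let $Z$ be proper and not exceptional. Define
$$\Gamma(Z)=\sum_x\Pr\big(Z\text{ contains exactly one of }
\fin(o(x)),\ \fin(o'(x))\big).$$
This is the cut function of a weighted graph on $\cJ$. Let
$g(y)=\Pr(\fin(y)\in Z)$ for each node $y$. Given two options $y,y'$, the set
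$Z$ separates their ends with probability at least $|g(y)-g(y')|$. Since
$g(x)=\E g(o(x))$,
\begin{equation}\label{energy}
\Gamma(Z)\geq\sum_x\E|g(o(x))-g(x)|\geq\sum_{x,y}m(x,y)|g(y)-g(x)| .
\end{equation}
The last sum is the average $m$-weight of the cuts $\{g>t\}$ for $0<t<1$, and
all of these have trace $Z$. So some $\cS$ with trace $Z$ has $m$-weight at
most $\Gamma(Z)$. By \eqref{close} and the choice of $Z$, we have
$K/2\leq c(\cS)\leq2\Gamma(Z)$. Thus $\Gamma(Z)\geq K/4$, and
$|\E I(Z)|=O(\beta\Gamma(Z))$ by \eqref{mean}.

Expose the values $o(x)$ from the top down. By \eqref{imb}, the increment of
the Doob martingale of $I(Z)$ at $x$ is $g(o(x))-g(x)$, multiplied by an
already known number in $\{0,\pm1\}$. By \eqref{energy}, the total
conditional variance is at most $\Gamma(Z)$. Freedman's inequality gives
\begin{equation}\label{dev}
\Pr\big(|I(Z)|>z^{-9}\Gamma(Z)\big)\leq2\exp(-z^{-18}\Gamma(Z)/12).
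\end{equation}

A \emph{switch} is a marked port that is not picked. To \emph{use} a switch
$x$ means to replace $o(x)$ by $o'(x)$. No sequence from another port passes
through a switch, whichever switches are used. So, by \eqref{imb}, using $x$
moves one unit of $I$ between $\fin(o(x))$ and $\fin(o'(x))$, and the effects
of different switches add up. By the symmetry between $o(x)$ and $o'(x)$, the
two directions are equally likely. Claim \ref{many}, with
$M=\rho\Gamma(Z)/2$, shows that at least $z^{-9}\Gamma(Z)$ switches move a
unit out of $Z$, except with probability $\exp(-z^{-9}\Gamma(Z))$.

Combine this with \eqref{dev}, and apply \eqref{count} to $\Gamma$ with
$\lambda=K/4$. With high probability, for every proper non-exceptional $Z$,
at least $I(Z)$ switches move a unit out of $Z$. On the event in
\eqref{zero} this holds for all $Z$, and also $I(\cJ)=0$. The max-flow
min-cut theorem then gives a set of switches whose use makes $I(\{J\})=0$ for
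every piece $J$. We call the resulting assignment \emph{final}.

The conclusions of the next two steps hold with high probability,
simultaneously for all sets of used switches. By \eqref{zero}, we may
therefore assume them for the final assignment.

\medskip\noindent\emph{Step 5. Connecting the pieces.}
The matched loose edges form arcs on $V$. They contain no cycle, since each
vertex has at most one kept edge to a higher vertex. So they partition $V$
into directed paths, possibly trivial. The negative port of the first vertex
of such a path and the positive port of its last vertex are assigned to
pieces. We say that the path \emph{joins} these two pieces, and we show that
the resulting multigraph on $\cJ$ is connected.

The \emph{trail} from a port $x$ goes to $o(x)$. It stops if $o(x)$ is a
piece, and otherwise continues from the mate of $o(x)$. Fix a proper $Z$, and
let $f(x)$ be the probability that the trail from $x$ stops in $Z$. The two
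trails from a vertex $v$ are independent, so $Z$ separates their ends with
probability
$$s_v=f(v^+)(1-f(v^-))+f(v^-)(1-f(v^+)).$$
Again $\Gamma'(Z)=\sum_vs_v$ is a cut function on $\cJ$. Put $\chi(v)=0$ if
$f(v^+)+f(v^-)\leq1$, and $\chi(v)=1$ otherwise. For a port $x$ of $v$, let
$r(x)=|f(x)-\chi(v)|$. Then $r(v^+)+r(v^-)\leq2s_v$.

Let $\cS$ consist of $Z$ and both ports of every vertex with $\chi(v)=1$.
Then $r(x)$ is the probability that $\cS$ separates $x$ from the end of its
trail. Writing $y^*$ for the mate of $y$, we see that $\cS$ separates $x$
from $o(x)$ with probability at most $r(x)+\sum_yp(x,y)r(y^*)$, where $y$
runs over the children of $x$. Every port has at most one parent, so the cut
$\cS$ has $m$-weight at most $2\sum_xr(x)\leq4\Gamma'(Z)$. On the other hand,
$\cS$ splits no vertex, so $c(\cS)\geq K$ by Claim \ref{cuts}(a). By
\eqref{close}, $\Gamma'(Z)\geq K/8$.

Consider the event that $Z$ separates the ends of the two trails from $v$,
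and that no port making a choice on these trails is marked. As
$\rho z^2\to0$, it has probability at least $s_v/2$. By Claim \ref{many} and
\eqref{count}, with high probability every proper $Z$ has such an event at a
vertex $v$ that is not picked. Neither port of $v$ can be taken, and the mate
of a child has no parent. So both trails are used, whichever switches are
used, and the path through $v$ joins a piece in $Z$ to a piece outside $Z$.

\medskip\noindent\emph{Step 6. The blocks are cyclic.}
The \emph{block} of a piece $J$ is its subgraph induced by the ports finally
assigned to it. It is balanced by Step 4. Let $W$ be the matrix of $J$, and
put $Q(x,y)=W(x,y)/(d_J(x)d_J(y))$. The entries of $Q$ are at most
$\varepsilon/\tau^2$, and
$\sum_xd_J(x)Q(x,y)=\sum_yd_J(y)Q(x,y)=1$.

Call $x$ a \emph{candidate} if $o(x)=J$, or if $x$ is marked and $o'(x)=J$.
These events are independent and have probabilities $b_x=(1\pm2\rho)d_J(x)$.
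By Chernoff's bound, with high probability each line of $Q$ has sum
$1\pm3\rho$ over the candidates. Multiplying the rows and columns of $Q$ by
$\sqrt{b_x}$ and $\sqrt{b_y}$ gives a matrix with
$\sigma_2\leq1-\gamma+2\rho$. Apply Lemma \ref{sample} first to sample the
columns and then to sample the rows, with $\xi=2\varepsilon/\tau^2$. With
high probability, the submatrix of $Q$ on the candidates has
$\sigma_2\leq1-\gamma+4\rho$.

Every port of the block is a candidate, and a candidate outside the block is
marked or picked. With high probability, the marked candidates contribute at
most $4\rho$ to each line sum, and the picked candidates contribute at most
$\rho$. For the second statement, condition on the choices at all ports of
one sign. Their parents have the other sign and choose independently; each
picks at most two ports, and the expected contribution is at most $8\theta$.

So the submatrix of $Q$ on the block has line sums $1\pm8\rho$ and
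$\sigma_2\leq1-\gamma/2$. We have $8\rho\leq\gamma^2/80$. If $C_1$ is large,
Lemmas \ref{exact} and \ref{cyclic} show that the block is cyclic.

\medskip\noindent\emph{Step 7. The Hamilton cycle.}
Choose a perfect matching in each block. Together with the matched loose
edges, these give a spanning union of directed cycles. Make the choice so
that the number of cycles is least. If we remove the matching of one block,
the cycles through that block break into paths, which define a bijection from
its negative ports to its positive ports. Since the block is cyclic, these
paths can be joined into one cycle. By minimality, only one cycle passes
through each block. By Step 5 it is the same cycle for all blocks, and every
cycle passes through a block. So there is just one cycle.
\end{proof}

\section{Proofs}

We prove Theorems \ref{main} and \ref{balanced} for weighted graphs with
weights at most $1$. Since $C$ is large, the hypotheses force $n$ to be large.

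\bigskip\noindent\textbf{Proof of Theorem \ref{main}.}
Write $\delta=\delta(G)$, and note that $\delta\geq\mu(G)/2\geq a(G)/2$.
Apply Lemma \ref{frac} to the weights $w/\delta$. We get a matrix $P$ with
entries at most $3/\delta\leq(\log n)^{-C_1}$. If $|S|\leq\delta/6$, then
every vertex of $S$ sends at least half of its $P$-weight out of $S$, so
$P(\partial S)\geq|S|/2$. If $\delta/6<|S|\leq n/2$, then \eqref{cut} gives
$w(\partial S)/\delta\geq a(G)/12$, and so
$$P(\partial S)\geq\frac{a(G)}{960\log2n}\geq(\log n)^{21}.$$
By Theorem \ref{struct}, $G$ is Hamiltonian.
{\hfill$\Box$}

\bigskip\noindent\textbf{Proof of Theorem \ref{regular}.}
Here $a(G)=d-\lambda_2$ and $\mu(G)\leq2d$, so Theorem \ref{main} applies.
{\hfill$\Box$}

\bigskip\noindent\textbf{Proof of Theorem \ref{ratio}.}
We may assume that $G$ is not complete. Then $\delta(G)\geq a(G)$ by
Fiedler's inequality \cite{Fi}, so $\delta(G)\geq\mu(G)/2$. Also
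$a(G)\geq\mu(G)/2\geq\delta(G)/2$. After increasing $C$, Theorem \ref{main}
applies.
{\hfill$\Box$}

\bigskip\noindent\textbf{Proof of Theorem \ref{paths}.}
Put $\omega=\mu(G)/n\leq1$. Obtain $G'$ by adding $t$ new vertices, each
joined to all other vertices with weight $\omega$. Each nonzero Laplacian
eigenvalue of $G'$ is $\omega n$, or $\omega(n+t)$, or $\lambda+\omega t$ for
a nonzero Laplacian eigenvalue $\lambda$ of $G$. So $a(G')\geq a(G)$ and
$\mu(G')=\omega(n+t)$. Moreover,
$$\delta(G')\geq\min\{\delta(G)+\omega t,\ \omega n\}\geq\omega(n+t)/2 .$$
After increasing $C$, Theorem \ref{main} gives a Hamilton cycle of $G'$.
Deleting the new vertices leaves at most $t$ paths that cover $V(G)$.
{\hfill$\Box$}

\bigskip\noindent\textbf{Proof of Theorem \ref{balanced}.}
Multiply all weights by $2/q(G)\leq1/k$. Lemma \ref{fracbip} gives a doubly
stochastic matrix supported on $G$, with entries at most $9/(\gamma^2k)$ and
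$\sigma_2\leq1-\gamma^2/8$. By Lemma \ref{cyclic}, $G$ is cyclic, and in
particular it has a perfect matching. Use any perfect matching as the
bijection $\psi$. Its union with the corresponding matching $\nu$ is a
Hamilton cycle.
{\hfill$\Box$}

\bigskip\noindent\textbf{Proof of Theorem \ref{nearly}.}
Write $a=a(G)$ and $q=q(G)\leq2n-1$. As before, $a\leq\delta(G)\leq q/2$, and
\eqref{bip} with $x=q/2$ gives $a\geq\gamma q/2$. Obtain a balanced graph
$G'$ by joining a new vertex to the $n$ vertices of the larger part, with
weight $q/(2n)$. The new vertex has degree $q/2\geq k$. The Laplacian of $G'$
differs from the block diagonal matrix $L\oplus(q/2)$ by a matrix of norm at
most $\xi=q/\sqrt n$. Hence $a(G')\geq a-\xi\geq\gamma q/4$ and
$q(G')\leq q+\xi$.

We check \eqref{bip} for $G'$ with $\gamma/2$ in place of $\gamma$. Only
those $x\geq k$ that lie between $a(G')$ and $q(G')$ matter. For these,
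$$(x-a(G'))(q(G')-x)\leq(x-a)(q-x)+2q\xi\leq(1-\gamma/2)x^2,$$
because $x\geq\gamma q/4$ and $\sqrt n\geq64\gamma^{-3}$. After increasing
$C$, Theorem \ref{balanced} shows that $G'$ is Hamiltonian. So $G$ is
traceable.
{\hfill$\Box$}

\section{Concluding remarks}

The proof of Theorem \ref{main} uses $a(G)$ only to bound the degrees and the
cuts with two large sides. It therefore gives a little more.

\begin{theorem}
Let $G$ be a graph on $n\geq3$ vertices with minimum degree
$\delta\geq\max\{\mu(G)/2,(\log n)^C\}$. If every cut with more than
$\delta/6$ vertices on each side has at least $\delta(\log n)^C$ edges, then
$G$ is Hamiltonian.
\end{theorem}

Some assumption on connectivity is needed, since a regular graph may have a
cut vertex. We have not optimized $C$, and our results say nothing about
graphs of bounded degree, which are covered by \cite{DMMPS,MTWZ} under much
stronger spectral hypotheses. In particular, we do not know whether Theorem
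\ref{ratio} holds without its degree assumption.

A graph with $\delta(G)\geq n/2$ has $a(G)\geq2\delta(G)-n+2\geq2$ \cite{Fi}.
A positive answer to the following question would thus contain Dirac's
theorem for all large orders. The Petersen graph shows that small degrees
have to be excluded.

\begin{problem}
Is there a constant $\delta_0$ such that every graph with $a(G)\geq2$ and
$\delta(G)\geq\max\{\mu(G)/2,\delta_0\}$ is Hamiltonian?
\end{problem}

\end{document}
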